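\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\begin{document}
\title{ON THE FREDHOLM INDEX AND AUTOMORPHISMS OF THE CALKIN ALGEBRAS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove, in ZFC, that every automorphism of the Calkin algebra preserves the Fredholm index. Thus no automorphism takes the unilateral shift to its adjoint, which answers a question of Brown, Douglas and Fillmore. The same is true for the Calkin algebra of $\ell_p$, $1<p<\infty$.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be an infinite dimensional complex Banach space. Write $B(X)$ and $K(X)$ for the bounded and the compact operators on $X$, and $\dot T$ for the class of $T\in B(X)$ in the Calkin algebra $Q(X):=B(X)/K(X)$. The element $\dot T$ is invertible exactly when $T$ is Fredholm, and then we put
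\[\ind\dot T:=\dim\ker T-\dim X/TX.\]
Let $H=\ell_2$ and let $S$ be the unilateral shift, so that $\ind\dot S=-1$. In \cite{BDF}, Brown, Douglas and Fillmore obtained the following classification.

\begin{theorem}\label{bdf}
Two normal elements $a,b\in Q(H)$ are unitarily equivalent if and only if they have the same spectrum and $\ind(a-\lambda)=\ind(b-\lambda)$ for every $\lambda$ outside it.
\end{theorem}

The index is defined by lifting to $B(H)$, and it is not clear that the algebra $Q(H)$ determines it. Since the index identifies $K_1(Q(H))$ with $\Z$, an automorphism either preserves it or changes its sign. Brown, Douglas and Fillmore asked whether the second case occurs, or equivalently, whether some automorphism takes $\dot S$ to $\dot S^*$. The weaker question of whether $Q(H)$ has outer automorphisms was settled by Phillips and Weaver \cite{PW} and by Farah \cite{Farah}.

\begin{theorem}\label{pwf}
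Under the Continuum Hypothesis, $Q(H)$ has outer automorphisms. Under the Open Coloring Axiom, all automorphisms of $Q(H)$ are inner.
\end{theorem}

The automorphisms constructed in \cite{PW} are inner on every separable subalgebra, so they preserve the index. Vaccaro \cite{Vaccaro} later showed that, under the Open Coloring Axiom, every unital endomorphism of $Q(H)$ is unitarily equivalent to an amplification $a\mapsto a\oplus\dots\oplus a$. In the other direction, Brian \cite{Brian} showed that, under the Continuum Hypothesis, the shift on $\ell_\infty/c_0$ is conjugate to its inverse. As far as we know, the original question has remained open without additional axioms.

Our starting point is the work of Boedihardjo and Johnson \cite{BJ} on mean ergodic convergence in Calkin algebras. A limit of Ces\`aro means in $Q(X)$ is defined by the algebra alone. As they observe, it lifts to a projection on $X$, but only up to a compact perturbation. We show that certain ergodic limits, coming from a group with property (T), have lifts good enough to detect the sign of the index. This gives the main result of the paper.

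\begin{theorem}\label{main}
Let $\Phi:Q(H)\to Q(H)$ be a unital $*$-homomorphism. Then there is an integer $n\geq0$ such that
\[\ind\Phi(a)=n\ind a\]
for every invertible $a\in Q(H)$. In particular, every automorphism of $Q(H)$ preserves the index, and none takes $\dot S$ to $\dot S^*$.
\end{theorem}

By Theorem \ref{bdf}, it follows that every automorphism of $Q(H)$ takes each normal element to a unitarily equivalent one.

The method also applies to Banach spaces. Recall that $X$ has the \emph{bounded compact approximation property} (BCAP) if some bounded net in $K(X)$ tends strongly to $I$.

\begin{theorem}\label{banach}
Let $1<p<\infty$, let $X$ be a superreflexive space with the BCAP, and let $\Phi:Q(\ell_p)\to Q(X)$ be a continuous unital homomorphism. Then there is an integer $n\geq0$ such that $\ind\Phi(a)=n\ind a$ for every invertible $a\in Q(\ell_p)$. In particular, every algebra automorphism of $Q(\ell_p)$ preserves the index.
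\end{theorem}

The idea of the proof is as follows. Let $\Gamma\subset G$ be a subgroup with property (T) and suppose that $t\Gamma t^{-1}\subset\Gamma$ for some $t\in G$. In every unitary representation of $G$, the element $t^{-1}$ acts as an isometry on the $\Gamma$-invariant vectors, and the index of an isometry is never positive. A representation in $Q(H)$ need not lift, so this does not apply to it directly. We therefore tensor it with finite dimensional representations $W_q$ of $G$ that are irreducible for $\Gamma$. When $\dim W_q$ is large, an almost invariant vector in $H\otimes W_q$ is spread over many dimensions of $H$, and compact errors hardly affect it. So the index is again nonpositive for all large $q$. It remains to find one representation for which this index is $-1$ for every $q$.

Three of the ingredients come from earlier work. The observation that such a pair $(\Gamma,t)$ turns the Kazhdan projection into a proper isometry is not ours. We recall it from the 2026 work of OpenAI and of Eckhardt on non-sofic and non-MF groups, although no result from that work is used. Tensoring with finite dimensional representations of a property (T) group in order to study extensions goes back to Wassermann \cite{Wassermann}; see also \cite{HLS}. Finally, our ultraproducts are versions, with matrix coefficients, of the Calkin representation \cite{Calkin} and of its extension to Banach spaces \cite[Theorem 2.1]{BJ}.

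\section{A sequence of operators of index $-1$}
In this section, $1<p<\infty$ is fixed; only $p=2$ is needed for Theorem \ref{main}. The letters $q$ and $r$ always denote odd primes.

Let $G$ be the group of all affine maps of $\Z[1/2]^3$ of the form
\[x\mapsto2^kAx+b,\qquad k\in\Z,\quad A\in SL_3(\Z),\quad b\in\Z[1/2]^3.\]
Let $\Gamma=\Z^3\rtimes SL_3(\Z)$ be the subgroup on which $k=0$ and $b\in\Z^3$, and let $t\in G$ be the map $x\mapsto2x$. Then $t\Gamma t^{-1}\subset\Gamma$. Hence, if $\theta$ is a representation of $G$ on a space $Z$ and $Z^\Gamma$ is the set of $\Gamma$-invariant vectors, then
\begin{equation}\label{compress}
\theta(t^{-1})Z^\Gamma\subset Z^\Gamma.
\end{equation}

Fix a finite generating set $\Sigma$ of $\Gamma$ containing the identity. The group $\Gamma$ has property (T) (see \cite[Chapter 1]{BHV}). Thus there is $\kappa>0$ such that, for every unitary representation $\theta$ of $\Gamma$ on a Hilbert space $Z$,
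\begin{equation}\label{T}
\sum_{s\in\Sigma}\|\theta(s)\xi-\xi\|^2\geq\kappa\,d(\xi,Z^\Gamma)^2,\qquad\xi\in Z.
\end{equation}
Property (T) also implies that every homomorphism $\Gamma\to\Z$ is zero.

Since $q$ is odd, $G$ acts on $\F_q^3$ by reduction modulo $q$. Let $\pi_q$ be the resulting unitary representation on
\[W_q:=\Big\{w\in\ell_2(\F_q^3):\sum_yw(y)=0\Big\},\qquad d_q:=\dim W_q=q^3-1.\]
The action of $\Gamma$ on $\F_q^3$ is doubly transitive, so $\pi_q|_\Gamma$ is irreducible. Below, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace norm and the Hilbert--Schmidt norm.

\begin{lemma}\label{density}
If $D\in B(W_q)$ is positive and $\tr D=1$, then
\[\sum_{s\in\Sigma}\|\pi_q(s)D\pi_q(s)^*-D\|_1\geq\kappa\Big(1-\frac{(\tr D^{1/2})^2}{d_q}\Big)\geq\kappa\Big(1-\frac{\operatorname{rank}D}{d_q}\Big).\]
\end{lemma}
\begin{proof}
Let $\Gamma$ act by conjugation on the Hilbert--Schmidt operators on $W_q$. The invariant vectors are the scalars, and the squared distance from $D^{1/2}$ to the scalars is $1-(\tr D^{1/2})^2/d_q$. The first inequality now follows from \eqref{T} and the Powers--St\o rmer inequality $\|D_1^{1/2}-D_2^{1/2}\|_2^2\leq\|D_1-D_2\|_1$ for positive $D_1,D_2$ \cite{PS}. The second is Cauchy--Schwarz.
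\end{proof}

A \emph{box} is a coset $a+2^k\Z^3$ with $a\in\Z[1/2]^3$ and $k\in\Z$. It is the union of eight cosets of $2^{k+1}\Z^3$, which we call its \emph{children}. Every box is a child of exactly one box. The group $G$ permutes the countable set $\mathcal B$ of boxes and preserves this relation.

Let $Y_p$ consist of all $f\in\ell_p(\mathcal B\times\bigsqcup_r\F_r^3)$ such that
\[\sum_{B\text{ a child of }C}f(B,x)=0\qquad\text{and}\qquad\sum_{x\in\F_r^3}f(B,x)=0,\]
the first for all $C$ and $x$, and the second for all $B$ and $r$. Subtracting averages shows that $Y_p$ is complemented, so it is isomorphic to $\ell_p$. The space $Y_2$ is a Hilbert space. The formula
\[(\sigma(g)f)(B,x):=f(g^{-1}B,g^{-1}x)\]
defines an isometric representation of $G$ on $Y_p$. Put $\sigma_q:=\sigma\otimes\pi_q$.

\begin{proposition}\label{shift}
For every $q$, the restriction of $\sigma_q(t^{-1})$ to $(Y_p\otimes W_q)^\Gamma$ is similar to the unilateral shift on $\ell_p$. In particular, it has index $-1$.
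\end{proposition}
\begin{proof}
We regard $f\in(Y_p\otimes W_q)^\Gamma$ as a function $f(B,x,y)$ with $y\in\F_q^3$. Fix a box $B$. For $m$ large, $B$ is fixed by the translations in $2^m\Z^3$ and by the elementary matrices with off-diagonal entry $2^m$.

If $r\neq q$, these translations act transitively on $\F_r^3\times\F_q^3$. So $f(B,\cdot,\cdot)$ is constant on this set, and hence zero. If $r=q$, the translations and matrices generate $\F_q^3\rtimes SL_3(\F_q)$, which is doubly transitive on $\F_q^3$. So $f(B,\cdot,\cdot)$ is a multiple of $\omega(x,y):=\delta_{xy}-q^{-3}$.

The function $\omega$ is $G$-invariant. Thus $(Y_p\otimes W_q)^\Gamma$ consists of the functions $h\otimes\omega$, where $h\in\ell_p(\mathcal B)$ is $\Gamma$-invariant and sums to zero over the children of every box. We determine such an $h$ on the children of $C=a+2^k\Z^3$. These are the boxes $a+2^kc+2^{k+1}\Z^3$ with $c\in\F_2^3$.

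Suppose that $k\geq0$. The translations in $2^k\Z^3$ belong to $\Gamma$ and permute the children transitively, so $h$ vanishes on them.

Suppose that $k<0$ and $0\notin C$. After applying an element of $SL_3(\Z)$, we may assume that $a=2^j(m,0,0)$ with $m$ odd and $j<k$. Consider the square zero matrices
\[N_1x=(0,x_1,0),\qquad N_2x=(0,0,x_1),\qquad N_3x=(x_1-x_2,x_1-x_2,0).\]
The matrices $I+2^{k-j}N_i$ belong to $SL_3(\Z)$ and fix $C$. They act on its children by adding to $c$ the vectors $(0,1,0)$, $(0,0,1)$ and $(1,1,0)$, respectively. These vectors span $\F_2^3$, so again $h$ vanishes on the children.

Finally, suppose that $k<0$ and $C=2^k\Z^3$. Then $\Gamma$ fixes the child $2^{k+1}\Z^3$ and is transitive on the other seven. So on these children $h$ is a multiple of the $\Gamma$-invariant function $h_k$ that equals $7$ at $2^{k+1}\Z^3$, equals $-1$ at the other seven children, and vanishes elsewhere.

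Therefore $(Y_p\otimes W_q)^\Gamma$ is the closed span of the vectors $h_k\otimes\omega$, $k=-1,-2,\dots$. These are disjointly supported and have equal norms. Since $\sigma_q(t^{-1})(h_k\otimes\omega)=h_{k-1}\otimes\omega$, the result follows.
\end{proof}

\section{The Calkin representation with matrix coefficients}
In this section, $\rho$ is an arbitrary homomorphism from $G$ into the unitary group of $Q(H)$. Put
\[\rho_q(g):=\rho(g)\otimes\pi_q(g)\in Q(H)\otimes B(W_q)=Q(H\otimes W_q).\]
Let $\delta:=\min\{\kappa,\kappa^2/(4|\Sigma|)\}$ and $\chi(x):=\max\{0,1-x/\delta\}$ for $x\geq0$. Define
\[e_q(\rho):=\chi\Big(\sum_{s\in\Sigma}(1-\rho_q(s))^*(1-\rho_q(s))\Big),\qquad v_q(\rho):=\rho_q(t^{-1})e_q(\rho)+1-e_q(\rho).\]
By \eqref{T}, in any Hilbert space representation of $Q(H\otimes W_q)$, the element $e_q(\rho)$ is the orthogonal projection onto the $\Gamma$-invariant vectors. It is the norm limit of the Ces\`aro means of $|\Sigma|^{-1}\sum_s\rho_q(s)$. By \eqref{compress}, $v_q(\rho)$ is an isometry.

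\begin{theorem}\label{lift}
For all but finitely many $q$, the element $v_q(\rho)$ lifts to an operator on $H\otimes W_q$ that is bounded below.
\end{theorem}
\begin{proof}
Choose a lift $u_g\in B(H)$ of $\rho(g)$ for each $g\in G$. The homomorphism $\ind\circ\rho$ vanishes on $\Gamma$, so we may take $u_s$ to be unitary for $s\in\Sigma$. Put
\[U_q(g):=u_g\otimes\pi_q(g),\qquad\Delta_q:=\sum_{s\in\Sigma}(I-U_q(s))^*(I-U_q(s)),\]
\[V_q:=U_q(t^{-1})\chi(\Delta_q)+I-\chi(\Delta_q).\]
Then $V_q$ is a lift of $v_q(\rho)$. It suffices to show that $\|V_q^*V_q-I\|\to0$ along every free ultrafilter $\mathcal U$ on the odd primes.

Let $\mathcal H$ be the ultraproduct $(H\otimes W_q)_{\mathcal U}$. Let $U(g)$, $\Delta$ and $V$ be the operators on $\mathcal H$ induced by the families above. Since the continuous functional calculus commutes with ultraproducts,
\[V=U(t^{-1})\chi(\Delta)+I-\chi(\Delta).\]
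We must show that $V$ is an isometry.

Let $J\subset\mathcal H$ be the closure of the set of all $(\xi_q)_{\mathcal U}$ for which there is a finite dimensional $F\subset H$, independent of $q$, with $\xi_q\in F\otimes W_q$. The subspace $J$ reduces every operator $(T\otimes b_q)_{\mathcal U}$, where $T\in B(H)$ and $(b_q)$ is bounded. In particular it reduces $U(g)$ and $\Delta$.

We first claim that $\Delta\geq\delta$ on $J$. Let $\xi=(\xi_q)_{\mathcal U}$, where the $\xi_q$ are unit vectors in $F\otimes W_q$. Define $D_q\in B(W_q)$ by
\[\tr(D_qb)=\langle(I\otimes b)\xi_q,\xi_q\rangle,\qquad b\in B(W_q).\]
Then $D_q$ is positive, $\tr D_q=1$ and $\operatorname{rank}D_q\leq\dim F$. For $s\in\Sigma$, the operator $u_s$ is unitary, so the matrix associated in the same way with $U_q(s)\xi_q$ is $\pi_q(s)D_q\pi_q(s)^*$. Hence
\[\|\pi_q(s)D_q\pi_q(s)^*-D_q\|_1\leq2\|U_q(s)\xi_q-\xi_q\|.\]
Since $d_q\to\infty$, Lemma \ref{density} gives $\sum_s\|U(s)\xi-\xi\|\geq\kappa/2$. By Cauchy--Schwarz,
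\[\langle\Delta\xi,\xi\rangle=\sum_{s\in\Sigma}\|U(s)\xi-\xi\|^2\geq\frac{\kappa^2}{4|\Sigma|}\geq\delta.\]
The claim follows by density. Consequently $\chi(\Delta)=0$ on $J$.

If $K\in K(H)$, then $K$ is a norm limit of finite rank operators, so $(K\otimes I)_{\mathcal U}$ has range in $J$. It also leaves $J^\perp$ invariant, and therefore vanishes on $J^\perp$. The operators $u_gu_h-u_{gh}$, $u_g^*u_g-I$ and $u_gu_g^*-I$ are compact. It follows that $g\mapsto U(g)|_{J^\perp}$ is a unitary representation of $G$.

By \eqref{T} and the claim, $\chi(\Delta)$ is the orthogonal projection of $\mathcal H$ onto $(J^\perp)^\Gamma$. By \eqref{compress}, $U(t^{-1})$ maps $(J^\perp)^\Gamma$ isometrically into itself. Thus $V$ is an isometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The index identifies $K_1(Q(H))$ with $\Z$. So there is $n\in\Z$ such that $\ind(\Phi\otimes\id)(a)=n\ind a$ for every invertible matrix $a$ over $Q(H)$. We show that $n\geq0$.

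Identify $H$ with $Y_2$, and let $\dot\sigma$ be the image of $\sigma$ in $Q(H)$. By \eqref{T}, $v_q(\dot\sigma)$ is the class of
\[\sigma_q(t^{-1})P_q+I-P_q,\]
where $P_q$ is the orthogonal projection onto $(H\otimes W_q)^\Gamma$. By Proposition \ref{shift}, $v_q(\dot\sigma)$ is a unitary of index $-1$ for every $q$. Therefore
\[v_q(\Phi\circ\dot\sigma)=(\Phi\otimes\id)(v_q(\dot\sigma))\]
is a unitary of index $-n$ for every $q$. By Theorem \ref{lift} applied to $\rho=\Phi\circ\dot\sigma$, it has an injective lift when $q$ is large. Hence $-n\leq0$.

If $\Phi$ is an automorphism, then $n$ is invertible in $\Z$, so $n=1$.
\end{proof}

{\bf Remark 1.} The obstruction lies in a separable subalgebra. The unitary $v_q(\dot\sigma)(\dot S\oplus1\oplus\dots\oplus1)^*$ has index zero, so it equals $\exp(ih_q)$ for a self-adjoint matrix $h_q$ over $Q(H)$. Let $\mathcal A$ be the C*-algebra generated by $\dot\sigma(G)$, $\dot S$ and the entries of all the $h_q$. The proof shows that $\ind\Psi(\dot S)\leq0$ for every unital $*$-homomorphism $\Psi:\mathcal A\to Q(H)$.

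{\bf Remark 2.} Let $\varphi$ be an automorphism of $\ell_\infty/c_0$ that conjugates the shift to its inverse, as in \cite{Brian}. Then $\varphi$ does not extend to an automorphism $\Phi$ of $Q(H)$. Otherwise $\Phi(\dot S)\dot S$ would commute with $\ell_\infty/c_0$, which is maximal abelian in $Q(H)$ \cite{JP}. It would then be the class of a diagonal unitary, giving $\ind\Phi(\dot S)=1$.

\section{The Calkin algebras of superreflexive spaces}
In this section, we prove Theorem \ref{banach}. Unitary lifts are no longer available, so the estimate on $J$ needs a different argument. We use Oppenheim's theorem \cite{Oppenheim} that $SL_3(\Z)$ has property (T) for uniformly convex spaces: in every isometric representation on such a space, the distance from a sequence of almost invariant unit vectors to the invariant vectors tends to zero.

\begin{lemma}\label{ergodic}
Let $\theta$ be a bounded representation of $\Gamma$ on a superreflexive space $Z$, and let $A_\theta:=|\Sigma|^{-1}\sum_{s\in\Sigma}\theta(s)$. There is a projection $P$ onto $Z^\Gamma$ such that $P\theta(g)=P$ for $g\in\Gamma$ and $\|A_\theta^k-P\|\to0$ geometrically.
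\end{lemma}
\begin{proof}
By \cite[Propositions 2.3 and 2.6]{BFGM}, we may renorm $Z$ so that it is uniformly convex and $\theta$ is isometric, and $Z^\Gamma$ has an invariant complement $Z'$. Let $P$ be the projection along $Z'$.

Suppose that $Z'$ contains almost invariant unit vectors $z_n$. By Oppenheim's theorem, we may assume that they are $SL_3(\Z)$-invariant. The translations by primitive vectors are all conjugate under $SL_3(\Z)$, and
\[(a,b,c)=(1,b-1,c)+(a-1,1,0)\]
is a sum of two primitive vectors. So $\sup_{g\in\Gamma}\|\theta(g)z_n-z_n\|\to0$. For large $n$, the point of least norm in the closed convex hull of the orbit of $z_n$ is then a nonzero invariant vector in $Z'$. This is impossible.

Since $\Sigma$ contains the identity, uniform convexity now gives $\|A_\theta|_{Z'}\|<1$.
\end{proof}

Let $X$ and $\Phi$ be as in Theorem \ref{banach}. We may assume that $X$ is uniformly convex, and we identify $\ell_p$ with $Y_p$. Choose lifts $u_g\in B(X)$ of $\Phi(\dot\sigma(g))$ with $\sup_g\|u_g\|<\infty$.

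For a finite dimensional Hilbert space $W$ with orthonormal basis $(w_j)$, we norm $X\otimes W$ by
\[\Big\|\sum_jx_j\otimes w_j\Big\|:=\Big(\mathbb E\Big\|\sum_j\gamma_jx_j\Big\|^2\Big)^{1/2},\]
where the $\gamma_j$ are independent standard complex Gaussians. Then $\|T\otimes b\|\leq\|T\|\|b\|$, and $X\otimes W$ is a subspace of the uniformly convex space $L_2(X)$. We norm $Y_p\otimes W$ in the same way. Put
\[A_q:=\frac1{|\Sigma|}\sum_{s\in\Sigma}u_s\otimes\pi_q(s).\]

To a family $(q_i)$ of odd primes and an ultrafilter $\mathcal U$ on its index set, we attach the following objects.
\begin{itemize}
\item $\mathcal X:=(X\otimes W_{q_i})_{\mathcal U}$, which is uniformly convex, and $A:=(A_{q_i})_{\mathcal U}$.
\item $J\subset\mathcal X$ is the closed span of the ranges of the operators $(K\otimes I)_{\mathcal U}$, $K\in K(X)$.
\item $Z:=\mathcal X/J$, with quotient map $\Pi$.
\end{itemize}
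Every operator $(T\otimes b_i)_{\mathcal U}$ leaves $J$ invariant, so it acts on $Z$. It acts there as zero if $T$ is compact. Hence the operators $(u_g\otimes\pi_{q_i}(g))_{\mathcal U}$ induce a bounded representation $\theta$ of $G$ on $Z$, and $A$ induces $A_\theta$. Let $P$ be the projection given by Lemma \ref{ergodic}.

Call $\xi=(\xi_i)_{\mathcal U}\in\mathcal X$ \emph{thin} if there are orthogonal projections $E_i$ on $W_{q_i}$ such that $(I\otimes E_i)\xi_i=\xi_i$ and $\lim_{\mathcal U}(\operatorname{rank}E_i)/d_{q_i}=0$. The thin vectors form a linear subspace that is invariant under $A$.

\begin{lemma}\label{thin}
If $\xi$ is thin, then $P\Pi\xi=0$.
\end{lemma}
\begin{proof}
Suppose that $z:=P\Pi\xi\neq0$. Choose $\eta\in Z^*$ with $\eta(z)=1$. Replacing $\eta$ by $\eta\circ P$, we may assume that $\eta$ is $\Gamma$-invariant. On the C*-algebra $\mathcal M:=(B(W_{q_i}))_{\mathcal U}$, define
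\[\phi(b):=\eta((I\otimes b)z).\]
Then $\phi(1)=1$. For $s\in\Gamma$, put $\pi(s):=(\pi_{q_i}(s))_{\mathcal U}$. On $Z$ we have
\[\theta(s)(I\otimes b)\theta(s)^{-1}=I\otimes\pi(s)b\pi(s)^*,\]
so $\phi$ is invariant under conjugation by $\pi(s)$.

We claim that $\phi$ is the trace $\tau(b):=\lim_{\mathcal U}(\tr b_i)/d_{q_i}$. Since $\mathcal X$ is reflexive, its dual is the ultraproduct of the duals. Thus $\phi(b)=\lim_{\mathcal U}\tr(T_ib_i)$ for matrices $T_i$ that are bounded in trace norm. The norm of any functional of this form is $\lim_{\mathcal U}\|T_i\|_1$. So the Jordan decompositions of the real and imaginary parts of $\phi$ are given by those of the real and imaginary parts of the $T_i$. By uniqueness, the terms of these decompositions are invariant.

It is therefore enough to consider an invariant state given by positive matrices $D_i$ of trace one. For such a state,
\[\lim_{\mathcal U}\|\pi_{q_i}(s)D_i\pi_{q_i}(s)^*-D_i\|_1=0,\qquad s\in\Sigma.\]
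By Lemma \ref{density},
\[\|D_i^{1/2}-d_{q_i}^{-1/2}I\|_2^2=2-2d_{q_i}^{-1/2}\tr D_i^{1/2}\longrightarrow0.\]
Hence $\|D_i-d_{q_i}^{-1}I\|_1\to0$, and the state is $\tau$. This proves the claim.

Since $\Pi A^k\xi\to z$, we can choose $k$ with $\|\eta\|\|z-\Pi A^k\xi\|<1$. Let $E=(E_i)_{\mathcal U}$ witness that $A^k\xi$ is thin. Then
\[1=\tau(1-E)=\eta\big((I\otimes(1-E))(z-\Pi A^k\xi)\big),\]
while the last expression has modulus less than $1$. This is a contradiction.
\end{proof}

The next lemma is where the BCAP is used. The last step of its proof adapts the argument of \cite[Theorem 2.1]{BJ}.

\begin{lemma}\label{cut}
Let $(q_i)$ be the sequence of all odd primes and let $\mathcal U$ be free. There are $k\geq1$ and $R\in K(X)$ such that $((I-R)\otimes I)A^k$ has norm at most $1/2$ on $J$.
\end{lemma}
\begin{proof}
We first check that the vectors $(\xi_q)_{\mathcal U}$ with $\xi_q\in F\otimes W_q$, for some finite dimensional $F\subset X$ independent of $q$, are dense in $J$. Given $K\in K(X)$ and $\varepsilon>0$, choose $F$ so that $K$ has norm less than $\varepsilon$ as a map into $X/F$. If $\zeta$ is in the unit ball of $X\otimes W_q$, then $(K\otimes I)\zeta$ is within $\varepsilon$ of $L_2(F)$ in $L_2(X)$. The projections of $L_2(X)$ onto Gaussian sums are uniformly bounded because $X$ is superreflexive \cite{Pisier}. Applying such a projection shows that $(K\otimes I)\zeta$ is within $C\varepsilon$ of $F\otimes W_q$, where $C$ depends only on $X$. This proves the density.

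Let $(R_\alpha)$ be a net in $K(X)$ that tends strongly to $I$, with $\|R_\alpha\|\leq\lambda$. Suppose that the conclusion fails for all $k$ and all $R=R_\alpha$. Let $j=(\alpha,m)$, where $m\geq1$. By the previous paragraph, and since $\mathcal U$ is closed under finite intersections, there are a prime $q_j$ and vectors $\xi_j^1,\dots,\xi_j^m$ in the unit ball of $X\otimes W_{q_j}$ such that each $\xi_j^k$ has tensor rank at most $d_{q_j}/m$ and
\[\|((I-R_\alpha)\otimes I)A_{q_j}^k\xi_j^k\|>1/2,\qquad k\leq m.\]
Put $\xi_j^k=0$ for $k>m$.

Let $\mathcal V$ be an ultrafilter containing all tails of the directed set of pairs $j$. Form the objects $\mathcal X',A',J',Z',\Pi',\theta',P'$ attached to $(q_j)$ and $\mathcal V$. Each $\xi^k:=(\xi_j^k)_{\mathcal V}$ is thin. The operator $((I-R_\alpha)\otimes I)_{\mathcal V}$ has norm at most $1+\lambda$. It vanishes on $J'$, because $\|(I-R_\alpha)K\|\to0$ for every compact $K$. Therefore, by Lemma \ref{thin},
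\[\frac1{2(1+\lambda)}\leq\|\Pi'(A')^k\xi^k\|=\|(A_{\theta'}^k-P')\Pi'\xi^k\|\leq\|A_{\theta'}^k-P'\|\]
for every $k$. This contradicts Lemma \ref{ergodic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{banach}]
The invertible group of $B(\ell_p)$ is connected \cite{Neubauer}. So two Fredholm operators of the same index on $Y_p\otimes W\cong\ell_p$ can be joined by a path of Fredholm operators. It follows that there is $n\in\Z$ such that $\ind(\Phi\otimes\id)(a)=n\ind a$ for every invertible matrix $a$ over $Q(\ell_p)$. We show that $n\geq0$.

Apply Lemma \ref{ergodic} to the $\ell_2$-sum of the representations $\sigma_q$. We obtain $c<1$, independent of $q$, such that the spectrum of $A_{\sigma_q}$ lies in $\{1\}\cup\{|z|\leq c\}$. Moreover, the Riesz projection $P_q$ of $A_{\sigma_q}$ at $1$ has range $(Y_p\otimes W_q)^\Gamma$. By Proposition \ref{shift},
\[V_q:=P_q\sigma_q(t^{-1})P_q+I-P_q\]
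has index $-1$.

Take $\mathcal U$, $k$ and $R$ as in Lemma \ref{cut}, and put
\[L_q:=((I-R)\otimes I)A_q^k,\qquad L:=(L_q)_{\mathcal U}.\]
Then $L_q$ lifts $(\Phi\otimes\id)(\dot A_{\sigma_q}^k)$. The operator $L$ has norm at most $1/2$ on $J$ and induces $A_\theta^k$ on $Z$. Choose a closed disc centered at $1$ that misses $\{|z|\leq\max(c^k,1/2)\}$ and contains no spectral point of $A_\theta^k$ other than $1$. Let $\mathcal C$ be its boundary.

For $z\in\mathcal C$, the operator $z-L$ is invertible on $J$ and on $Z$, and hence on $\mathcal X$. By compactness of $\mathcal C$, there is a set of primes in $\mathcal U$ for which the operators $z-L_q$, $z\in\mathcal C$, are invertible with uniformly bounded inverses. For these $q$, define
\[\widetilde P_q:=\frac1{2\pi i}\oint_{\mathcal C}(z-L_q)^{-1}\,dz,\qquad\widetilde V_q:=\widetilde P_q(u_{t^{-1}}\otimes\pi_q(t^{-1}))\widetilde P_q+I-\widetilde P_q.\]
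The projection $\widetilde P_q$ lifts $(\Phi\otimes\id)(\dot P_q)$. So $\widetilde V_q$ lifts $(\Phi\otimes\id)(\dot V_q)$ and has index $-n$.

Let $\widetilde P$ and $\widetilde V$ be the ultraproducts of these operators. Then $\widetilde P$ is the Riesz projection of $L$ for the disc, so $\widetilde PJ=0$ and $\Pi\widetilde P=P\Pi$. If $x\in\widetilde P\mathcal X$, then $x=\widetilde P(x-y)$ for every $y\in J$, and hence $\|x\|\leq\|\widetilde P\|\|\Pi x\|$. Also $\Pi x\in Z^\Gamma$, so \eqref{compress} gives
\[\Pi\widetilde Vx=P\theta(t^{-1})\Pi x=\theta(t^{-1})\Pi x.\]
Thus $\widetilde V$ is bounded below on $\widetilde P\mathcal X$. It leaves this subspace invariant and is the identity on $\ker\widetilde P$, so it is bounded below on $\mathcal X$. Consequently $\widetilde V_q$ is injective for some $q$, and $-n\leq0$.

Finally, $Q(\ell_p)$ is a simple unital Banach algebra, so its automorphisms are continuous \cite{Johnson}. Applying the first assertion to an automorphism and to its inverse gives $n=1$.
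\end{proof}

{\bf Remark 3.} Every continuous automorphism $\Psi$ of $Q(L_p(0,1))$, $1<p<\infty$, also preserves the index. The invertible group of $B(L_p)$ is connected \cite{Mityagin}, so $\Psi$ multiplies the index by $\pm1$. A complemented copy of $\ell_p$ makes $Q(\ell_p)$ a corner of $Q(L_p)$. By \cite[Lemma 2.6]{BJ}, $\Psi$ maps this corner onto $Q(X)$ for a complemented subspace $X$ of $L_p$. Theorem \ref{banach} then shows that the sign is $+1$.

\end{document}
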